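\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\dd}{\mathrm d}
\newcommand{\BW}{\mathrm{BW}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}

\title{The Theta Series of Barnes--Wall Lattices in Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(\BW_N\) be the Barnes--Wall lattice of dimension \(N=2^m\), scaled to have covolume one. We prove that its theta series has the same threshold as that of a random lattice: as \(N\to\infty\),
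\[
\sum_{x\in\BW_N}e^{-\pi s\|x\|^2}\longrightarrow1\qquad\text{for every }s>1.
\]
No lattices of covolume one have this property for any \(s<1\), so the smoothing parameter of \(\BW_N\) is asymptotically optimal. We deduce that the Gaussian heuristic gives the number of vectors of each admissible norm above \((1+o(1))N/(2\pi)\), with relative error tending to zero. More generally, the same threshold holds for \(M\otimes\BW_N\), where \(M\) is any lattice without sublattices of covolume less than one and \(N\) need only be polylogarithmic in the rank of \(M\). The proof combines the Clifford symmetries of the recursive construction with the entropic polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}

Barnes and Wall \cite{BW} constructed a lattice in each dimension \(N=2^m\) and found its minimum and its kissing number. Their lattices are the Euclidean counterparts of the Reed--Muller codes \cite{Forney} and are closely tied to the Clifford groups \cite{NRS}. Much less is known about their longer vectors. Grigorescu and Peikert \cite{GP} bounded the number of lattice points in a ball whose radius is less than the minimum distance. Extending a gap theorem of Nebe, Cao, Hu, Huang and Yang \cite{CHHY} recently found all norms below twice the minimum, and asked what recursive methods can say about larger norms. As in their paper, a norm is a squared length.

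We study the theta series, and with it the number of vectors of each large norm. For a lattice or a lattice coset \(\Lambda\), put
\[
\Theta_\Lambda(s):=\sum_{x\in\Lambda}e^{-\pi s\|x\|^2}\qquad(s>0).
\]
By Poisson summation, a lattice of dimension \(N\) and covolume one satisfies
\begin{equation}\label{eq:lower}
\Theta_\Lambda(s)\ge\max\{1,s^{-N/2}\}.
\end{equation}
The average over all such lattices is \(1+s^{-N/2}\), by Siegel's mean value theorem. Thus a random lattice asymptotically attains \eqref{eq:lower} for every \(s\ne1\). Our main result says that the Barnes--Wall lattices do so as well.

Let \(\BW_N\) be the Barnes--Wall lattice of dimension \(N=2^m\) and covolume one. Its minimum is \(d_N:=\sqrt{N/2}\), and its kissing number is \(\kappa_N:=\prod_{j=1}^m(2^j+2)\). For \(m\ge2\) its norms lie in \(\gamma\Z\), where \(\gamma=2\) for odd \(m\) and \(\gamma=\sqrt2\) for even \(m\).

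\begin{theorem}\label{thm:main}
There is an absolute constant \(c>0\) such that the following hold as \(N\to\infty\).
\begin{enumerate}
\item[(i)] Uniformly for \(s\ge1+N^{-c}\), we have \(\Theta_{\BW_N}(s)=1+O(e^{-N^c})\). For fixed \(s>1\),
\begin{equation}\label{eq:theta-asymptotic}
\Theta_{\BW_N}(s)=1+(1+o(1))\,\kappa_Ne^{-\pi sd_N}.
\end{equation}
\item[(ii)] Uniformly for \(u\in\gamma\Z\) with \(u\ge(1+N^{-c})N/(2\pi)\),
\begin{equation}\label{eq:shells}
\#\{x\in\BW_N:\|x\|^2=u\}
=\bigl(1+O(e^{-N^c})\bigr)\,\frac{\gamma\,\pi^{N/2}u^{N/2-1}}{\Gamma(N/2)}.
\end{equation}
\end{enumerate}
\end{theorem}

Since \(\Theta_{\BW_N}(s)=s^{-N/2}\Theta_{\BW_N}(1/s)\), part (i) also covers \(s<1\). The main term in \eqref{eq:shells} is the one predicted by the Gaussian heuristic, namely \(\gamma\) times the derivative in \(u\) of the volume of a ball of radius \(\sqrt u\).

Part (i) has several standard interpretations. The smoothing parameter \cite{MR} of \(\BW_N\) tends to \(1\), which is the least possible limit. The flatness factor \cite{LLBS} tends to zero at every volume-to-noise ratio below \(2\pi\), and \(2\pi\) cannot be increased. For \(0<\alpha<\pi\), the energy of \(\BW_N\) under the potential \(e^{-\alpha r^2}\) is asymptotic to the lower bound of Cohn and de Courcy-Ireland \cite{CdCI} for arbitrary configurations of density one.

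Such behavior is usually obtained by averaging, for instance over Construction~A lattices \cite{LLBS}, even unimodular lattices \cite{BS} or symplectic lattices \cite{HK}. It does not follow from modularity alone, since it fails for orthogonal sums of copies of \(E_8\). For an individual lattice, the general tool is the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD24}; see \cite{LRR} for a recent approach. Call a lattice \emph{weakly stable} if all its sublattices, of all ranks, have covolume at least one. That theorem bounds the theta series of a weakly stable lattice of rank \(g\) once \(s\) is of order \(\log^2g\), and \(\Z^g\) shows that order \(\log g\) is necessary in general.

We derive Theorem~\ref{thm:main} from the following result. It shows that tensoring with a Barnes--Wall lattice removes the logarithmic loss and gives the sharp constant.

\begin{theorem}\label{thm:tensor}
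There is an absolute constant \(C\) with the following property. Let \(M\) be a weakly stable lattice of rank \(g\), let \(N\ge2\) be a power of two, and let \(0<\varepsilon\le1\). Then
\[
\Theta_{M\otimes\BW_N}(s)\le1+\varepsilon
\qquad\text{whenever}\qquad
s\ge1+CN^{-1/610}\log^4(gN/\varepsilon).
\]
\end{theorem}

Recall that the smoothing parameter \(\eta_\varepsilon(\Lambda)\) is the least \(t>0\) with \(\Theta_{\Lambda^*}(t^2)\le1+\varepsilon\). Let \(\eta_{\det}(M)\) be the maximum of \(\covol(M')^{-1/\rk M'}\) over the nonzero sublattices \(M'\) of \(M^*\).

\begin{corollary}\label{cor:all}
For every lattice \(M\) of rank \(g\), and \(N,\varepsilon,C\) as above,
\[
2^{-1/N}\le\frac{\eta_\varepsilon(M\otimes\BW_N)}{\eta_{\det}(M)}
\le1+CN^{-1/610}\log^4(gN/\varepsilon).
\]
Moreover, for every \(s>0\),
\begin{equation}\label{eq:siegel}
\lim_{N\to\infty}\Theta_{M\otimes\BW_N}(s)^{1/N}
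=\max_{M'\subseteq M}\frac{s^{-\rk(M')/2}}{\covol(M')},
\end{equation}
where the zero sublattice contributes \(1\).
\end{corollary}

As \(M\) varies, \eqref{eq:siegel} gives the exponential growth rate of the Siegel theta series of \(\BW_N\), in every degree and at every purely imaginary argument.

We now describe the proof. Over \(\Z[i]\), the Barnes--Wall lattices are the tensor powers \(B_n\) of one lattice of rank two. For any \(\Z[i]\)-lattice \(K\), the theta series of \(B_2\otimes K\) is a sum of squares of coset masses, indexed by pairs of vectors over \(\F_2\). Clifford symmetry and the Cauchy--Schwarz inequality give
\[
\Theta_{B_2\otimes K}(s)\le\Theta_K(s)^4.
\]
The logarithmic loss in this inequality is at least the mutual information of the two indices. If the loss is small, the theorem of Gowers, Green, Manners and Tao \cite{GGMT} shows that the distribution of the cosets is close to a mixture of uniform distributions on affine subspaces. A correlation inequality for Gaussian mass then reduces the problem to subspaces invariant under the Clifford symmetries, and these are easy to list. The resulting recursion shrinks the window around \(s=1\) by a constant factor each time the dimension is multiplied by four.

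The idea of combining the polynomial Freiman--Ruzsa theorem with symmetry is due to Abbe, Sandon, Shashkov and Viazovska \cite{ASSV}, who used it to study the capacity of Reed--Muller codes. Our reduction to invariant subspaces is modeled on Bost's argument for slopes of tensor products with an irreducible factor; see \cite{CN}.

Section~\ref{sec:prelim} collects the facts we need about Gaussian mass and the lattices \(B_n\). Sections~\ref{sec:cosets} and~\ref{sec:entropy} establish the coset decomposition and the main inequality. Section~\ref{sec:window} proves Theorem~\ref{thm:tensor} and its corollary, and Section~\ref{sec:norms} proves Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} discusses what remains open. All logarithms are natural.

\section{Gaussian Mass and the Barnes--Wall Lattices}\label{sec:prelim}

\subsection{Inequalities for Gaussian Mass}

Covolumes and duals are taken in the real span of a lattice, and \(\rk\) denotes the rank over \(\Z\). If \(\Lambda'\subseteq\Lambda\) is primitive, we identify \(\Lambda/\Lambda'\) with the projection of \(\Lambda\) orthogonal to \(\Lambda'\). Poisson summation gives
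\begin{equation}\label{eq:poisson}
\Theta_\Lambda(s)=\frac{s^{-\rk(\Lambda)/2}}{\covol(\Lambda)}\,\Theta_{\Lambda^*}(1/s)
\end{equation}
and, for every vector \(y\),
\begin{equation}\label{eq:coset}
\Theta_{y+\Lambda}(s)\le\Theta_\Lambda(s).
\end{equation}
Applying \eqref{eq:coset} in each fiber of the projection, we obtain
\begin{equation}\label{eq:subquotient}
\Theta_\Lambda(s)\le\Theta_{\Lambda'}(s)\,\Theta_{\Lambda/\Lambda'}(s).
\end{equation}
We also use two theorems of Regev and Stephens-Davidowitz.

\begin{theorem}[{\cite[Theorem~5.1]{RSD17}}]\label{thm:correlation}
If \(\Lambda\) and \(\Lambda'\) are sublattices of a common lattice, then for every \(s>0\),
\[
\Theta_\Lambda(s)\,\Theta_{\Lambda'}(s)\le\Theta_{\Lambda+\Lambda'}(s)\,\Theta_{\Lambda\cap\Lambda'}(s).
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{RSD24}}]\label{thm:reverse}
There is an absolute constant \(C_0\ge1\) such that every weakly stable lattice \(\Lambda\) of rank at most \(d\) satisfies \(\Theta_\Lambda\bigl(C_0\log^2(2d)\bigr)\le3/2\).
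\end{theorem}

\subsection{Semistable Lattices}

For \(\Lambda\ne0\), put \(\nu(\Lambda):=\covol(\Lambda)^{2/\rk\Lambda}\). Multiplying all norms by \(t\) multiplies \(\nu\) by \(t\). The lattice \(\Lambda\) is \emph{semistable} if \(\nu(\Lambda')\ge\nu(\Lambda)\) for every nonzero sublattice \(\Lambda'\). In that case \(\Lambda^*\) and \(\Lambda\perp\Lambda\) are semistable, and every nonzero quotient lattice of \(\Lambda\) has \(\nu\le\nu(\Lambda)\).

Every lattice has a unique \emph{canonical filtration}
\[
0=\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda_l=\Lambda
\]
by primitive sublattices such that the quotients \(\Lambda_j/\Lambda_{j-1}\) are semistable and \(\nu(\Lambda_j/\Lambda_{j-1})\) is strictly increasing in \(j\). These facts are due to Stuhler and Grayson; see \cite{Grayson}.

A \emph{Gaussian lattice} is a lattice in a Hermitian space that is closed under multiplication by \(i\). Its \emph{complex rank} is its rank over \(\Z[i]\), and its Euclidean dual equals its Hermitian dual. By uniqueness, its canonical filtration consists of Gaussian lattices. Tensor products of Gaussian lattices are taken over \(\Z[i]\).

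\subsection{The Gaussian Lattices \texorpdfstring{\(B_n\)}{Bn}}

Put \(\phi:=1+i\), and let \(L\subset\mathbb C^2\) have the \(\Z[i]\)-basis \(e_1=(1,1)\), \(e_2=(\phi,0)\). For any Gaussian lattice \(K\),
\begin{equation}\label{eq:squaring}
L\otimes K=\{(x,y)\in K^2:x-y\in\phi K\}.
\end{equation}
Define
\[
B_0:=\Z[i],\qquad B_1:=2^{-1/4}L,\qquad B_n:=B_1^{\otimes n}.
\]
The Hermitian Gram matrix of \(L\) has determinant \(2\) and entries divisible by \(\phi\), so \(L^*=\phi^{-1}L\). Hence \(B_n\) has covolume one and is isometric to its dual as a Gaussian lattice. Its underlying Euclidean lattice is \(\BW_N\) with \(N=2^{n+1}\). For this identification, the minimum and the divisibility of norms, see \cite[Section~2]{CHHY}. For a lattice \(M\) over \(\Z\), we have an isometry
\begin{equation}\label{eq:scalars}
M\otimes_\Z\BW_N\cong B_n\otimes M[i],\qquad\text{where }M[i]:=M\otimes_\Z\Z[i]\cong M\perp M.
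\end{equation}

As in \cite[Section~3]{CHHY}, we use the Clifford unitaries
\[
S:=\begin{pmatrix}1&0\\0&i\end{pmatrix},\qquad
\widetilde H:=\frac1\phi\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
Direct calculation gives
\begin{equation}\label{eq:gates}
S(ue_1+ve_2)=iu\,e_1+(v-iu)\,e_2,\qquad
\widetilde H(ue_1+ve_2)=v\,e_1-iu\,e_2.
\end{equation}
Thus both are automorphisms of \(L\). On \(L/\phi L\cong\F_2^2\) they induce \((u,v)\mapsto(u,u+v)\) and \((u,v)\mapsto(v,u)\), which generate \(\mathrm{GL}_2(\F_2)\).

\section{Coset Decompositions and Invariant Sublattices}\label{sec:cosets}

\subsection{Two Steps of the Recursion}

Fix a Gaussian lattice \(K\), and put \(G:=K/\phi K\), a vector space over \(\F_2\). Let
\[
P:=\phi^{-1}(L\otimes K)=\{(u/\phi+v,\ u/\phi):u,v\in K\}.
\]
The displayed vector is \(\phi^{-1}(e_1\otimes u+e_2\otimes v)\). Reducing \(u\) and \(v\) modulo \(\phi\) therefore identifies \(P/\phi P\) with \(G^2\). For \((u,v)\in G^2\), let \(p_s(u,v)>0\) be the value at \(s\) of the theta series of the corresponding coset of \(\phi P\). Put \(a_s(u):=p_s(u,0)\).

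\begin{lemma}\label{lem:cosets}
For every \(s>0\) and all \(u,v\in G\),
\begin{gather}
p_s(u,v)=p_s(v,u)=p_s(u,u+v),\label{eq:symmetry}\\
p_s(u,v)\le a_s(u),\qquad\sum_{u\in G}a_s(u)=\Theta_K(s)^2,\label{eq:domination}\\
\Theta_{B_2\otimes K}(s)=\sum_{u,v\in G}p_s(u,v)^2.\label{eq:squares}
\end{gather}
\end{lemma}

\begin{proof}
The maps \(S\otimes1\) and \(\widetilde H\otimes1\) are isometries of \(P\), so \eqref{eq:gates} gives \eqref{eq:symmetry}.

By \eqref{eq:squaring}, \(\phi P\) is the disjoint union of the sets \((x+\phi K)^2\) for \(x\in G\). Fix a representative of \(u\) in \(K\), and put \(w(x):=\Theta_{u/\phi+x+\phi K}(s)\). By the Cauchy--Schwarz inequality,
\[
p_s(u,v)=\sum_{x\in G}w(x+v)w(x)\le\sum_{x\in G}w(x)^2=a_s(u).
\]
The union of the cosets indexed by \(\{0\}\times G\) is \(K^2\). Since \(a_s(u)=p_s(0,u)\), this proves \eqref{eq:domination}.

Finally, \(B_2\otimes K=2^{-1/2}L\otimes L\otimes K\) is isometric to \(L\otimes P\). By \eqref{eq:squaring}, the latter consists of the pairs of vectors of \(P\) that lie in the same coset of \(\phi P\). This gives \eqref{eq:squares}.
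\end{proof}

\subsection{Sublattices of Largest Normalized Mass}

For a Gaussian lattice \(J\) and \(t>0\), define
\begin{equation}\label{eq:Q}
Q_J(t):=\max_{\phi J\subseteq\Lambda\subseteq J}\frac{\Theta_\Lambda(t)}{[\Lambda:\phi J]^{1/2}}.
\end{equation}
The maximum is over all intermediate subgroups. Each is a Gaussian lattice, because \(i\equiv1\pmod\phi\).

\begin{lemma}\label{lem:invariant}
Let \(M\) be a Gaussian lattice and let \(J=B_n\otimes M\). The maximum in \eqref{eq:Q} is attained at \(\Lambda=B_n\otimes M'\) for some \(M'\) with \(\phi M\subseteq M'\subseteq M\).
\end{lemma}

\begin{proof}
Any two intermediate lattices satisfy
\[
[\Lambda:\phi J]\,[\Lambda':\phi J]=[\Lambda+\Lambda':\phi J]\,[\Lambda\cap\Lambda':\phi J].
\]
Together with Theorem~\ref{thm:correlation}, this shows that the sum of two maximizers is a maximizer. Hence there is a unique largest maximizer \(\Lambda\), and it is invariant under every unitary automorphism of \(J\).

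Write \(J/\phi J=V\otimes(M/\phi M)\), where \(V=(\F_2^2)^{\otimes n}\). By \eqref{eq:gates}, the subspace \(\Lambda/\phi J\) is invariant under \(\mathrm{GL}_2(\F_2)\) acting on any one factor of \(V\). This group spans the algebra of all \(2\times2\) matrices over \(\F_2\). Therefore \(\Lambda/\phi J\) is invariant under \(\operatorname{End}(V)\otimes1\), and so it equals \(V\otimes W\) for a subspace \(W\) of \(M/\phi M\). Take \(M'\) to be the preimage of \(W\).
\end{proof}

\section{Entropy and the Interpolation Inequality}\label{sec:entropy}

\subsection{An Entropy Bound for Symmetric Pairs}

Let \(\HH\) denote Shannon entropy, and put \(\mathbf I(X:Y):=\HH(X)+\HH(Y)-\HH(X,Y)\). For a positive function \(w\) on a finite set and a random element \(X\) of that set, Gibbs' inequality states that
\begin{equation}\label{eq:gibbs}
\HH(X)+\E\log w(X)\le\log\sum_xw(x),
\end{equation}
with equality when the law of \(X\) is proportional to \(w\).

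For random elements \(X,Y\) of a finite vector space over \(\F_2\), the Ruzsa distance is
\[
\dd[X;Y]:=\HH(X'+Y')-\tfrac12\HH(X)-\tfrac12\HH(Y),
\]
where \(X',Y'\) are independent copies of \(X,Y\). For a subspace \(W\), write \(\dd[X;W]\) for the distance from \(X\) to a uniform element of \(W\). Explicitly,
\begin{equation}\label{eq:distance}
2\,\dd[X;W]=2\HH(X\bmod W)+\log|W|-\HH(X).
\end{equation}

Part (a) of the next theorem is the entropic polynomial Freiman--Ruzsa theorem \cite[Theorem~1.8]{GGMT}. Part (b) is Tao's entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}, in the form given in \cite[Appendix~A]{GGMT}.

\begin{theorem}\label{thm:pfr}
Let \(X,Y\) be random elements of a finite vector space over \(\F_2\).
\begin{enumerate}
\item[(a)] There is a subspace \(W\) with \(\dd[X;W]+\dd[Y;W]\le11\,\dd[X;Y]\).
\item[(b)] If \(X,Y\) are jointly distributed and \(Z=X+Y\), then
\[
\sum_z\Pr(Z=z)\,\dd\bigl[(X\mid Z=z);(Y\mid Z=z)\bigr]
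\le3\,\mathbf I(X:Y)+2\HH(Z)-\HH(X)-\HH(Y).
\]
\end{enumerate}
\end{theorem}

For a function \(p\) on a finite set and a subset \(W\), write \(p(W):=\sum_{x\in W}p(x)\).

\begin{lemma}\label{lem:entropy}
Let \(G\) be a finite vector space over \(\F_2\), and let \(p\) be a positive function on \(G^2\) such that
\[
p(x+W)\le Q\,|W|^{1/2}
\]
for all \(x\in G^2\) and all subspaces \(W\subseteq G^2\). Let \(A=(U,V)\) be a random element of \(G^2\) such that \(U\), \(V\) and \(U+V\) have the same law. Then
\[
\HH(A)+2\,\E\log p(A)\le2\log Q+126\,\mathbf I(U:V).
\]
\end{lemma}

\begin{proof}
First let \(X\) be any random element of \(G^2\), and let \(W\) be any subspace. Applying \eqref{eq:gibbs} on each coset of \(W\) gives
\[
\HH(X)-\HH(X\bmod W)+\E\log p(X)\le\log Q+\tfrac12\log|W|.
\]
By \eqref{eq:distance}, this is equivalent to
\begin{equation}\label{eq:near-subspace}
\HH(X)+2\,\E\log p(X)\le2\log Q+2\,\dd[X;W].
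\end{equation}
We will apply this to conditioned copies of \(A\).

Put \(h:=\HH(U)\) and \(I:=\mathbf I(U:V)\), so that \(\HH(A)=2h-I\). Sample \((U_1,U_2)\) with the law of \(A\). Given this pair, sample \(V_1,V_2\) independently, with \(V_j\) distributed as \(V\) conditioned on \(U=U_j\). Then each \(A_j:=(U_j,V_j)\) has the law of \(A\), and
\[
\HH(A_1,A_2)=(2h-I)+2(h-I)=4h-3I,\qquad\mathbf I(A_1:A_2)=I.
\]

We bound the entropy of \(V_1+V_2\) by the usual argument with paths of length three. Consider the two tuples
\[
(V_1+U_1,\ U_1+U_2,\ U_2+V_2)\qquad\text{and}\qquad(V_1,V_2).
\]
Their entropies are at most \(3h\) and \(2h\). Each determines \(V_1+V_2\), and together they determine \((A_1,A_2)\). Submodularity of entropy gives
\[
\HH(V_1+V_2)\le3h+2h-(4h-3I)=h+3I.
\]
Since \(\HH(U_1+U_2)=h\), the sum \(Z:=A_1+A_2\) satisfies \(\HH(Z)\le\HH(A)+4I\). Consequently,
\begin{equation}\label{eq:conditioning}
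\HH(A_1)-\HH(A_1\mid Z)=\HH(Z)-\HH(A_2\mid A_1)\le5I.
\end{equation}

Let \(X_z:=(A_1\mid Z=z)\). The variable \((A_2\mid Z=z)\) is a translate of \(X_z\), and translation does not change Ruzsa distances. By Theorem~\ref{thm:pfr}(b), the average of \(\dd[X_z;X_z]\) is at most \(3I+8I=11I\). By Theorem~\ref{thm:pfr}(a), there are subspaces \(W_z\) such that the average of \(2\,\dd[X_z;W_z]\) is at most \(121I\). Averaging \eqref{eq:near-subspace} over \(z\), we find
\[
\HH(A_1\mid Z)+2\,\E\log p(A_1)\le2\log Q+121I.
\]
Adding \eqref{eq:conditioning} gives the stated bound.
\end{proof}

\subsection{The Interpolation Inequality}

From now on, put \(\theta:=1/127\).

\begin{proposition}\label{prop:interpolation}
Let \(K\) be a Gaussian lattice, let \(s',s''>0\), and put \(s=(1-\theta)s'+\theta s''\). Then
\[
\log\Theta_{B_2\otimes K}(s)
\le4(1-\theta)\log\Theta_K(s')+2\theta\log Q_{B_1\otimes K}\bigl(s''/\sqrt2\bigr).
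\]
\end{proposition}

\begin{proof}
Let \(A=(U,V)\in G^2\) have law proportional to \(p_s^2\), and put \(I:=\mathbf I(U:V)\). By \eqref{eq:symmetry}, the variables \(U\), \(V\) and \(U+V\) have the same law. Keeping this \(A\) fixed, define
\[
R(t):=\HH(A)+2\,\E\log p_t(A)\qquad(t>0).
\]
Each \(p_t(u,v)\) is a sum of exponentials in \(t\), so it is log-convex and \(R\) is convex. By \eqref{eq:squares} and the equality case of \eqref{eq:gibbs},
\begin{equation}\label{eq:convexity}
\log\Theta_{B_2\otimes K}(s)=R(s)\le(1-\theta)R(s')+\theta R(s'').
\end{equation}

For the first term, \eqref{eq:domination} and \eqref{eq:gibbs} give
\[
R(s')\le2\HH(U)-I+2\,\E\log a_{s'}(U)\le4\log\Theta_K(s')-I.
\]

For the second term, note that multiplication by \(2^{1/4}/\phi\) maps \(B_1\otimes K\) onto \(P\) and divides norms by \(\sqrt2\). Hence \(Q:=Q_{B_1\otimes K}(s''/\sqrt2)\) equals \(Q_P(s'')\). For a subspace \(W\subseteq G^2\), the number \(p_{s''}(W)\) is the Gaussian mass of the preimage of \(W\) in \(P\). By \eqref{eq:coset} and \eqref{eq:Q},
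\[
p_{s''}(x+W)\le p_{s''}(W)\le Q\,|W|^{1/2}.
\]
Lemma~\ref{lem:entropy} therefore gives \(R(s'')\le2\log Q+126I\). Since \(1-\theta=126\theta\), the terms in \(I\) cancel in \eqref{eq:convexity}.
\end{proof}

\section{Contraction of the Critical Window}\label{sec:window}

\subsection{A Recursion over Semistable Lattices}

Fix \(g\ge1\). Let \(\mathcal S_g\) be the class of nonzero semistable Gaussian lattices \(M\) of covolume one and complex rank \(r(M)\le g\). Define
\[
f_n(s):=\sup_{M\in\mathcal S_g}\frac{\log\Theta_{B_n\otimes M}(s)}{2^nr(M)},
\qquad
\psi_n(s):=f_n(s)+\tfrac12\log s.
\]
The function \(f_n\) is nonincreasing, and the bounds below show that it is finite. Since \(\mathcal S_g\) is closed under duality, \eqref{eq:poisson} gives
\begin{equation}\label{eq:duality}
f_n(1/s)=f_n(s)+\log s,\qquad\psi_n(1/s)=\psi_n(s).
\end{equation}

Let \(M\) be any Gaussian lattice of complex rank at most \(g\). Suppose that the quotients in its canonical filtration have complex ranks \(r_j\) and values \(\nu=t_j\). The \(j\)th quotient is \(\sqrt{t_j}\) times a member of \(\mathcal S_g\). Tensoring the filtration with \(B_n\) and using \eqref{eq:subquotient}, we obtain
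\begin{equation}\label{eq:filtration}
\log\Theta_{B_n\otimes M}(s)\le2^n\sum_jr_jf_n(t_js).
\end{equation}

\begin{lemma}\label{lem:recursion}
Let \(n\ge0\) and \(s',s''>0\), and put \(s=(1-\theta)s'+\theta s''\). Then
\[
f_{n+2}(s)\le(1-\theta)f_n(s')
+\theta\Bigl(\,\sup_{s''/\sqrt2\le w\le\sqrt2s''}\psi_{n+1}(w)-\tfrac12\log(\sqrt2s'')\Bigr).
\]
\end{lemma}

\begin{proof}
Let \(M\in\mathcal S_g\) and \(J=B_{n+1}\otimes M\). By Lemma~\ref{lem:invariant}, \(Q_J(s''/\sqrt2)\) is attained at some \(B_{n+1}\otimes M'\) with \(\phi M\subseteq M'\subseteq M\). Let \(r_j\) and \(t_1<\dots<t_l\) be the data of the canonical filtration of \(M'\).

The first step of this filtration is a sublattice of \(M\), so \(t_1\ge1\). The last quotient contains, with finite index, a quotient of the semistable lattice \(\phi M\), so \(t_l\le\nu(\phi M)=2\). Comparing covolumes gives
\[
[M':\phi M]=\prod_j(2/t_j)^{r_j}.
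\]
Put \(w_j:=t_js''/\sqrt2\), which lies in \([s''/\sqrt2,\sqrt2s'']\). By \eqref{eq:filtration},
\[
\begin{aligned}
\log Q_J(s''/\sqrt2)
&\le2^{n+1}\sum_jr_j\bigl(f_{n+1}(w_j)-\tfrac12\log(2/t_j)\bigr)\\
&=2^{n+1}\sum_jr_j\bigl(\psi_{n+1}(w_j)-\tfrac12\log(\sqrt2s'')\bigr).
\end{aligned}
\]
Insert this into Proposition~\ref{prop:interpolation} with \(K=B_n\otimes M\), and divide by \(2^{n+2}r(M)\). The lemma follows because \(\sum_jr_j=r(M)\).
\end{proof}

\subsection{Iterating the Recursion}

Fix \(0<\delta<1\). For \(\sigma\ge1\), say that level \(n\) has \emph{window} \(\sigma\) if
\begin{equation}\label{eq:window}
\psi_n(s)\le\delta+\tfrac12\log\max\{\sigma,s,1/s\}\qquad\text{for all }s>0.
\end{equation}
In particular, \(f_n(s)\le\delta\) for \(s\ge\sigma\). The property persists when \(\sigma\) is increased. By \eqref{eq:duality} and the monotonicity of \(f_n\), it suffices to check \eqref{eq:window} for \(1\le s\le\sigma\). On that interval it reads \(f_n(s)\le\delta+\frac12\log(\sigma/s)\).

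\begin{lemma}\label{lem:contraction}
Put \(q:=1-\theta(1-1/\sqrt2)\). If levels \(n\) and \(n+1\) have window \(\sigma\), then levels \(n+2\) and \(n+3\) have window \(\sigma':=1+q(\sigma-1)\).
\end{lemma}

\begin{proof}
Put \(\rho:=1+(\sigma-1)/\sqrt2\). Then
\[
\sigma'=(1-\theta)\sigma+\theta\rho\le\sigma,\qquad\sigma\le\sqrt2\rho,\qquad\sigma\le\rho^2.
\]
Let \(1\le s\le\sigma'\), and put \(\lambda:=s/\sigma'\in[1/\sigma,1]\). We apply Lemma~\ref{lem:recursion} with \(s'=\lambda\sigma\) and \(s''=\lambda\rho\).

Since \(1\le s'\le\sigma\), the hypothesis at level \(n\) gives \(f_n(s')\le\delta-\frac12\log\lambda\). Since \(1/\rho\le s''\le\rho\), every \(w\) in the supremum satisfies \(\max\{\sigma,w,1/w\}\le\sqrt2\rho\). The hypothesis at level \(n+1\) thus gives
\[
\psi_{n+1}(w)-\tfrac12\log(\sqrt2s'')\le\delta+\tfrac12\log(\rho/s'')=\delta-\tfrac12\log\lambda.
\]
Hence \(f_{n+2}(s)\le\delta+\frac12\log(\sigma'/s)\), and level \(n+2\) has window \(\sigma'\). It also has window \(\sigma\), so the same argument applies to levels \(n+1\) and \(n+2\).
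\end{proof}

\begin{proposition}\label{prop:window}
Put \(b:=C_0\log^2(4g)+\log(1/\delta)\). Every level \(n\ge0\) has window \(1+4b^2N^{-1/610}\), where \(N=2^{n+1}\).
\end{proposition}

\begin{proof}
A lattice \(M\in\mathcal S_g\) is weakly stable, so its nonzero vectors have norm at least one. Theorem~\ref{thm:reverse} then gives \(\Theta_M(b)\le1+\frac12\delta^{\pi}\), and hence \(f_0(b)\le\delta\). Since \(B_1\otimes M\subseteq2^{-1/4}M^2\), we also have \(f_1(\sqrt2b)\le\delta\).

Let \(n\in\{0,1\}\). By \eqref{eq:duality}, \(f_n(s)+\log s\) is nondecreasing, so
\[
\psi_n(s)\le\delta+\log(\sqrt2b)\qquad(1\le s\le\sqrt2b).
\]
The same bound holds for \(\sqrt2b\le s\le2b^2\), because \(f_n(s)\le\delta\) there. Thus levels \(0\) and \(1\) have window \(2b^2\).

By Lemma~\ref{lem:contraction}, every level \(n\) has window \(1+2b^2q^{\lfloor n/2\rfloor}\). Finally, \(q<e^{-0.0023}<4^{-1/610}\) and \(4^{\lfloor n/2\rfloor}\ge N/4\), so \(q^{\lfloor n/2\rfloor}\le2N^{-1/610}\).
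\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Let the quotients in the canonical filtration of \(M\) have ranks \(r_j\) and values \(\nu=t_j\). Tensoring with \(\Z[i]\) gives the canonical filtration of \(M[i]\), with complex ranks \(r_j\) and the same \(t_j\). By \eqref{eq:scalars} and \eqref{eq:filtration},
\begin{equation}\label{eq:real-filtration}
\log\Theta_{M\otimes\BW_N}(s)\le\frac N2\sum_jr_jf_n(t_js).
\end{equation}
Weak stability gives \(t_j\ge1\) for all \(j\). Apply Proposition~\ref{prop:window} with \(\delta=\varepsilon/(gN)\), so that \(b=O(\log^2(gN/\varepsilon))\). For \(s\ge1+4b^2N^{-1/610}\), the right side of \eqref{eq:real-filtration} is at most \(\varepsilon/2\le\log(1+\varepsilon)\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
For any sublattice \(M'\subseteq M\), applying \eqref{eq:poisson} to \(M'\otimes\BW_N\) gives
\begin{equation}\label{eq:sub-lower}
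\Theta_{M\otimes\BW_N}(s)\ge\bigl(s^{-\rk(M')/2}/\covol(M')\bigr)^N.
\end{equation}
The dual of \(M\otimes\BW_N\) is isometric to \(M^*\otimes\BW_N\). Thus \eqref{eq:sub-lower}, applied to \(M^*\), gives the lower bound for \(\eta_\varepsilon\). The upper bound is Theorem~\ref{thm:tensor} for the weakly stable lattice \(\eta_{\det}(M)M^*\).

Inequality \eqref{eq:sub-lower} is also the lower bound in \eqref{eq:siegel}. For the upper bound, let \(n\to\infty\) and then \(\delta\to0\) in Proposition~\ref{prop:window}. This gives \(\limsup_nf_n(s)\le\max\{0,-\log s\}\). Inequality \eqref{eq:real-filtration} holds for every \(M\), so
\[
\limsup_{N\to\infty}\Theta_{M\otimes\BW_N}(s)^{1/N}\le\prod_{j:\,t_js<1}(t_js)^{-r_j/2}.
\]
Since the \(t_j\) increase, the product equals \(s^{-\rk(M')/2}/\covol(M')\) for a member \(M'\) of the canonical filtration.
\end{proof}

\section{The Distribution of Norms}\label{sec:norms}

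Throughout this section \(N\) is large, and we put
\[
\sigma:=1+N^{-1/700},\qquad\varepsilon:=\exp\bigl(-N^{1/20000}\bigr).
\]
Since \(1/610-4/20000>1/700\), Theorem~\ref{thm:tensor} with \(M=\Z\) gives
\begin{equation}\label{eq:sparse}
\Theta_{\BW_N}(\sigma)\le1+\varepsilon.
\end{equation}
We deduce Theorem~\ref{thm:main} with \(c=1/30000\).

\subsection{Norms Comparable to the Minimum}

We need a rough count of short vectors, which follows from the splitting argument used in \cite{GP}.

\begin{lemma}\label{lem:list}
Let \(\beta_n(R)\) be the largest number of points of \(B_n\) in a closed ball of squared radius \(R\cdot2^{n/2}\). For fixed \(R\ge0\), the quantity \(\log\beta_n(R)\) is bounded by a polynomial in \(n\).
\end{lemma}

\begin{proof}
After rescaling, we count points of \(L^{\otimes n}\), whose minimum is \(2^n\), in a ball of squared radius \(R2^n\). In particular, \(\beta_n(R)=1\) for \(0\le R<1/4\).

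Let \(R\ge1/4\) and \(n\ge1\). Use \eqref{eq:squaring} to write a lattice point in the ball as \((x,y)\), and write the center as \((x_0,y_0)\). At the cost of a factor of two, we may assume that \(\|x-x_0\|^2=\alpha2^{n-1}\) with \(\alpha\le R\). There are at most \(\beta_{n-1}(R)\) such \(x\), and at most one has \(\alpha<1/4\). Given \(x\), the vector \(y\) lies in \(x+\phi L^{\otimes(n-1)}\) and satisfies \(\|y-y_0\|^2\le(2R-\alpha)2^{n-1}\). This leaves at most \(\beta_{n-1}(R-\alpha/2)\) choices. Hence
\[
\beta_n(R)\le2\beta_{n-1}(R)\bigl(1+\beta_{n-1}(R-1/8)\bigr).
\]
Taking logarithms and summing over \(n\) proves the lemma by induction on \(\lfloor8R\rfloor\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The first assertion follows from \eqref{eq:sparse}. For the second, fix \(s>1\), and put \(s_1:=(1+s)/2\) and \(R:=4s/(s-1)\). No norm of \(\BW_N\) lies strictly between \(d_N\) and \(3d_N/2\); this is Nebe's gap theorem, which is contained in \cite[Theorem~1.1]{CHHY}. Separating the norms at most \(Rd_N\) from the larger ones, we obtain
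\[
0\le\Theta_{\BW_N}(s)-1-\kappa_Ne^{-\pi sd_N}
\le\beta_n(R)\,e^{-3\pi sd_N/2}+\Theta_{\BW_N}(s_1)\,e^{-2\pi sd_N}.
\]
By Lemma~\ref{lem:list} and \eqref{eq:sparse}, the right side is \(o(e^{-\pi sd_N})\).
\end{proof}

\subsection{Norms Above the Threshold}

The principle that modularity turns a bound such as \eqref{eq:sparse} into a count of large norms is familiar from Hartman, Keller and Stoica \cite{HKS}. To control each individual coefficient, we apply the maximum principle to the cuspidal part of the theta series.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Put \(k:=N/2\), which is a multiple of four, and \(\ell:=2/\gamma\in\{1,\sqrt2\}\). On the upper half-plane, the function
\[
F(\tau):=\sum_{x\in\BW_N}e^{\pi i\tau\|x\|^2}
\]
satisfies \(F(\tau+\ell)=F(\tau)\) and \(F(-1/\tau)=\tau^kF(\tau)\). These two substitutions generate a Hecke group with fundamental domain
\[
\mathcal F:=\{\tau:|\tau|\ge1,\ |\operatorname{Re}\tau|\le\ell/2\};
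\]
see \cite{BK}. Each point of \(\mathcal F\) has imaginary part at least \(1/\sqrt2\), and maximizes the imaginary part in its orbit. The lower left entry of a group element lies in \(\Z\cup\sqrt2\Z\). Hence a point with imaginary part \(y\le1\) is equivalent to a point of \(\mathcal F\) with imaginary part in \([y,1/y]\).

\medskip\noindent\textit{Step 1: the Eisenstein series.}
Let
\[
E_k(\tau):=1+\frac{(2\pi)^k}{\Gamma(k)\zeta(k)}\sum_{j\ge1}\Bigl(\sum_{a\mid j}a^{k-1}\Bigr)e^{2\pi ij\tau}.
\]
Put \(E:=E_k\) if \(\ell=1\). If \(\ell=\sqrt2\), put
\[
E(\tau):=\frac{E_k(\tau/\sqrt2)+2^{k/2}E_k(\sqrt2\tau)}{1+2^{k/2}}.
\]
In both cases \(E\) obeys the same transformation laws as \(F\) and has constant term \(1\). For positive \(u\in\gamma\Z\), its coefficient of \(e^{\pi iu\tau}\) is
\begin{equation}\label{eq:eisenstein}
\bigl(1+O(2^{-k/2})\bigr)\mu(u),\qquad\mu(u):=\frac{\gamma\pi^ku^{k-1}}{\Gamma(k)},
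\end{equation}
uniformly in \(u\). The function \(u\mapsto\gamma^{-1}\sigma^k\mu(u)e^{-\pi\sigma u}\) is a unimodal probability density bounded by \(\pi\sigma\). Comparing its sum with its integral gives \(E(i\sigma)-1=O(\sigma^{-k})\), which is at most \(\varepsilon\) for large \(N\).

Put \(D:=F-E\). Both \(F-1\) and \(E-1\) have nonnegative coefficients supported on \(u\ge1\). Together with \eqref{eq:sparse}, this yields
\begin{equation}\label{eq:high}
|D(\tau)|\le2\varepsilon\,e^{-\pi(\im\tau-\sigma)}\qquad(\im\tau\ge\sigma).
\end{equation}

\medskip\noindent\textit{Step 2: the rest of the fundamental domain.}
The function \(\Phi(\tau):=(\im\tau)^{k/2}|D(\tau)|\) is invariant under the Hecke group. The holomorphic function \(T(\tau):=D(\tau)e^{-3ik\tau/4}\) satisfies
\[
|T(\tau)|=\Phi(\tau)\,\omega(\im\tau)^k,\qquad\omega(y):=y^{-1/2}e^{3y/4},
\]
and \(\omega\) is increasing for \(y\ge2/3\). Note that \(2/3<1/\sqrt2\).

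Let \(\tau_0\) maximize \(|T|\) on the compact set \(\mathcal F_\sigma:=\{\tau\in\mathcal F:\im\tau\le\sigma\}\), and suppose that \(\im\tau_0<\sigma\). The largest imaginary part in the orbit of \(\tau\) depends continuously on \(\tau\). Thus every \(\tau\) near \(\tau_0\) is equivalent to some \(\tau'\in\mathcal F_\sigma\), and \(\im\tau'\ge\im\tau>2/3\). It follows that
\[
|T(\tau)|\le|T(\tau')|\le|T(\tau_0)|,
\]
so \(T\) is constant by the maximum principle. In every case, therefore, the maximum on \(\mathcal F_\sigma\) is attained where \(\im\tau=\sigma\). By \eqref{eq:high},
\begin{equation}\label{eq:low}
|D(\tau)|\le2\varepsilon\,e^{3k(\sigma-\im\tau)/4}\qquad(\tau\in\mathcal F_\sigma).
\end{equation}

\medskip\noindent\textit{Step 3: the coefficients.}
Let \(u\) be as in the theorem, and put \(\xi:=\pi u/k\ge1+N^{-c}\). Let \(\im\tau=1/\xi\), and let \(y\in[1/\xi,\xi]\) be the imaginary part of an equivalent point of \(\mathcal F\). If \(y\ge\sigma\), then \(ye^{-\pi(y-\sigma)}\le\sigma\le2\), and \eqref{eq:high} gives
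\[
\Phi(\tau)\le4\varepsilon\,y^{k/2-1}\le4\varepsilon\,\xi^{k/2-1}.
\]
If \(y\le\sigma\), then \eqref{eq:low} and the inequality \(1-y\le-\log y\) give
\[
\Phi(\tau)\le2\varepsilon\,e^{k(\sigma-1)}y^{-k/4}
\le2\varepsilon\,e^{k(\sigma-1)}\xi^{k/4}\le2\varepsilon\,\xi^{k/2-1}.
\]
The last step holds for large \(N\), because \(\sigma-1=N^{-1/700}\) and \(\log\xi\ge N^{-c}/2\).

Hence \(|D(\tau)|\le4\varepsilon\xi^{k-1}\) on the line \(\im\tau=1/\xi\). Integrating over a period shows that the coefficient of \(e^{\pi iu\tau}\) in \(D\) has absolute value at most \(4\varepsilon e^k\xi^{k-1}\). On the other hand, Stirling's formula gives
\[
\mu(u)=\frac{\gamma\pi k^k}{k!}\,\xi^{k-1}\gg k^{-1/2}e^k\xi^{k-1}.
\]
With \eqref{eq:eisenstein}, the coefficient of \(e^{\pi iu\tau}\) in \(F\) is therefore \(\bigl(1+O(\varepsilon\sqrt k+2^{-k/2})\bigr)\mu(u)\). This proves \eqref{eq:shells}.
\end{proof}

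\section{Conclusion}\label{sec:conclusion}

We have found the asymptotics of the theta series of the Barnes--Wall lattices at every \(s\ne1\), and the number of vectors of each norm above \((1+o(1))N/(2\pi)\). The same argument gives a reverse Minkowski theorem with the sharp constant for tensor products with a Barnes--Wall lattice. Our exponents are small and have not been optimized, so the results say little in dimensions of practical size.

Two questions remain. At \(s=1\), inequalities \eqref{eq:sparse} and \eqref{eq:poisson} give only \(\log\Theta_{\BW_N}(1)=O(N^{1-1/700})\), and it would be interesting to know whether \(\Theta_{\BW_N}(1)\) is bounded. For norms \(u\) proportional to \(N\) but below \(N/(2\pi)\), we obtain only the upper bound \(e^{(1+o(1))\pi u}\) for the number of vectors, and we do not know the true growth rate.

\end{document}
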